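\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\TV}{\operatorname{Tot.Var.}}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\step}[1]{\medskip\noindent STEP #1.}
\newenvironment{pf}[1][Proof]{\medskip\noindent{\bf #1.}}{\hfill$\square$\medskip}

\begin{document}
\title{\bf Finite Time BV Blow-up for Exact Entropy Solutions to the p-system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct exact, piecewise Lipschitz entropy solutions of the p-system whose total variation blows up in finite time. For every polytropic gas with $\gamma>1$, this happens for BV data whose density vanishes at one point. For two suitable smooth, decreasing and strictly convex pressure laws, it happens for Lipschitz data with uniformly positive density. With the first law the density stays uniformly positive, but is not bounded above. With the second the density is bounded, and a vacuum forms at the blow-up time.
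\end{abstract}

\section{Introduction}

Glimm's theorem \cite{G} gives global BV bounds for one-dimensional systems of conservation laws when the data have small total variation. Large solutions can blow up in finite time \cite{J,BJ}, but the $3\times3$ systems in these examples have no strictly convex entropy. Whether the total variation can blow up for the systems of continuum physics is a long-standing question \cite{B}. The basic test case is the p-system
\begin{equation}\label{1}
v_t-u_x=0,\qquad u_t+p(v)_x=0,
\end{equation}
for the velocity $u$ and the specific volume $v=1/\rho$ of an isentropic gas. Throughout the paper the pressure satisfies
\begin{equation}\label{P}
p\in C^\infty(]0,\infty[),\qquad p'<0<p'',\qquad p(0+)=+\infty,\qquad p(+\infty)=0 .
\end{equation}
The system is then strictly hyperbolic and genuinely nonlinear, and the energy is a strictly convex entropy.

Large BV solutions exist globally for the isothermal gas \cite{N}, and under Bakhvalov's condition on $p$ \cite{Ba}. For $p=1/(3v^3)$, Bressan, Chen and Zhang \cite{BCZ} constructed approximate solutions, with exact wave strengths but wrong wave speeds, whose total variation blows up. They observed that their patterns fail for exact solutions, and conjectured that exact solutions obey global BV bounds. Unbounded growth of approximate solutions was obtained in \cite{BCZZ} whenever Bakhvalov's condition fails. In \cite{BCZ2} the blow-up was made compatible with the decay of rarefactions, still with errors in the speeds. For a specially designed pressure law, Krupa \cite{K} used convex integration to produce weak solutions of infinite variation. These contain no shocks, so that they meet the Lax conditions vacuously, but the method cannot accommodate a strictly convex entropy. This leaves the following question.

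\begin{itemize}
\item[{\bf (Q)}] {\it Can the total variation of an exact entropy solution of (\ref{1}), with BV initial data, blow up in finite time?}
\end{itemize}

We show that it can. Call a weak solution on a compact time interval {\it regular} if it takes values in a compact subset of $\{v>0\}$, has uniformly bounded variation, and is locally Lipschitz outside finitely many points and finitely many Lipschitz shock curves, along which the Lax inequalities hold. A solution on $[0,T[$ is regular if it is regular on every $[0,T']$ with $T'<T$. Regular solutions satisfy the entropy inequality for the energy \cite{Sm}.

Our first result covers the pressure law of \cite{BCZ}. As in that paper, waves are measured by the Riemann invariants, which we call $r,s$ and normalize so that $u=s-r$.

\begin{theorem}\label{T1}
Let $p(v)=p_0v^{-\gamma}$, with $p_0>0$ and $\gamma>1$. There is an entropy solution on $[0,1[\,\times\R$ whose Riemann invariants are bounded and have finite variation at each time $t\in[0,1[$, while
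$$\lim_{t\to1-}\TV\{u(t,\cdot)\}=+\infty .$$
The density vanishes only at $x=0$. Away from this line the solution is locally Lipschitz, except for two Lax shocks.

Moreover, there are regular solutions on $[0,1]$ whose initial Riemann invariants are uniformly bounded in $L^\infty\cap BV$, and for which $\TV\{u(1,\cdot)\}$ is arbitrarily large.
\end{theorem}

In the next two results the initial data are Lipschitz continuous, constant on each of two half lines $\{x\le -x_0\}$ and $\{x\ge x_0\}$, and take values in a compact subset of $\{v>0\}$.

\begin{theorem}\label{T2}
There are a pressure law satisfying (\ref{P}), initial data as above, and a regular solution on a bounded interval $[0,T[$, such that $u$ and $v$ are bounded and
\begin{equation}\label{blow}
\lim_{t\to T-}\TV\{u(t,\cdot)\}=+\infty .
\end{equation}
In particular, the density is uniformly positive on $[0,T[\,\times\R$.
\end{theorem}

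\begin{theorem}\label{T3}
There are a pressure law satisfying (\ref{P}), initial data as above, and a regular solution on a bounded interval $[0,T[$, such that the velocity, the density and the sound speed are bounded, (\ref{blow}) holds, and
$$\lim_{t\to T-}\ \inf_x\rho(t,x)=0 .$$
\end{theorem}

Thus (\ref{P}) implies neither a BV bound nor a lower bound on the density, even on bounded time intervals.

The growth comes from the amplification of waves that cross a shock with large Mach number. This effect goes back to Liu and Smoller \cite{LS} and drives Example~1 of \cite{BCZ}. The new point is to feed the shock with compressions of both families. These can be traced backward in time without breaking. Hence we can prescribe the states along the shock, and let successive oscillations emerge on widely separated scales, where they have no time to decay. The same backward construction allows us to nest infinitely many interaction patterns. As in \cite{K}, the pressure laws in Theorems~\ref{T2} and~\ref{T3} are designed to fit the pattern.

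All three solutions leave every compact subset of $\{v>0\}$; in Theorem~\ref{T2} this happens because the density is not bounded above. We do not decide whether blow-up is possible within a compact set of states, nor whether it is possible for a polytropic gas with uniformly positive initial density.

\section{Elementary waves for the p-system}\label{s2}

Let $c=\sqrt{-p'(v)}$, let $h(v)$ be a primitive of $-c$, and let $I$ be the range of $h$. We regard $v,p,c$ as functions of $h\in I$, so that
\begin{equation}\label{h}
\frac{dv}{dh}=-\frac1c,\qquad \frac{dp}{dh}=c,\qquad \mu\doteq\frac1{2c}\frac{dc}{dh}>0 .
\end{equation}
For Lipschitz solutions, (\ref{1}) is equivalent to
\begin{equation}\label{RI}
r_t-cr_x=0,\quad s_t+cs_x=0,\qquad\hbox{where}\quad r=\frac{h-u}2,\quad s=\frac{h+u}2 .
\end{equation}
The system is invariant under translations and dilations of the $t$-$x$ plane, and under the addition of a constant to $u$. It is also invariant under the reflection $(x,u)\mapsto(-x,-u)$, which exchanges $r$ and $s$.

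\medskip\noindent{\bf Shocks.} For $h_-<h_+$ set
$$\Phi=\sqrt{(p_+-p_-)(v_--v_+)},\qquad \sigma=\frac{\Phi}{v_--v_+},\qquad g=\frac{h_+-h_-+\Phi}2 .$$
A left state $(r_-,s_-)$ and a right state $(r_+,s_+)$ are joined by a Lax 1-shock if and only if $h_-<h_+$ and $u_--u_+=\Phi(h_-,h_+)$, see \cite{Sm}. The last condition can be written as
\begin{equation}\label{RH}
r_+-r_-=g(h_-,h_+).
\end{equation}
The shock has speed $-\sigma$, and we call $g$ its strength. By convexity and the Cauchy--Schwarz inequality,
\begin{equation}\label{ineq}
c_-<\sigma<c_+,\qquad h_+-h_-<g<\Phi,\qquad 0<s_--s_+<g .
\end{equation}
From (\ref{h}) one computes
\begin{equation}\label{dg}
\frac{\partial g}{\partial h_\pm}=\pm\frac{(c_\pm+\sigma)^2}{4c_\pm\sigma}.
\end{equation}
Therefore, if $r_-$ and $r_+$ are held fixed,
\begin{equation}\label{amp}
\frac{ds_+}{ds_-}=\frac{c_+(c_-+\sigma)^2}{c_-(c_++\sigma)^2}\ \ge\ \frac{\sigma^2}{4c_-c_+}.
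\end{equation}

Assume that $r_++s_-=h_-+g$ belongs to $I$. Consider a 1-compression from $(r_-,s_-)$ to $(r_+,s_-)$ which focuses at a point $Z$. The Riemann problem at $Z$ is solved by the above shock, followed by a centered 2-rarefaction from $(r_+,s_+)$ to $(r_+,s_-)$. We then say that the shock is {\it created at} $Z$.

\medskip\noindent{\bf Simple waves.} Let a Lipschitz curve $(t(\xi),x(\xi))$ carry states $(r,s(\xi))$, with $r$ constant and $s$ Lipschitz. The lines $X(t,\xi)=x(\xi)+c(\xi)(t-t(\xi))$ carry a Lipschitz simple 2-wave as long as
\begin{equation}\label{J}
J(t,\xi)\doteq-X_\xi=c\,t'-x'+c_\xi\,(t(\xi)-t)
\end{equation}
is uniformly positive. If $s'\ge0$ the wave is a compression, and $J$ can only increase backward in time.

\medskip\noindent{\bf Characteristic coordinates.} Let $s(\xi)$, $r(\eta)$ be Lipschitz, and evaluate $c,\mu$ at $h=r(\eta)+s(\xi)$. Let $a,b$ be locally bounded and satisfy
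\begin{equation}\label{ab}
a_\eta=-\mu s'b,\qquad b_\xi=-\mu r'a .
\end{equation}
Then the forms
\begin{equation}\label{tx}
dt=c^{-1/2}(a\,d\xi+b\,d\eta),\qquad dx=c^{1/2}(-a\,d\xi+b\,d\eta)
\end{equation}
are closed. (The weight $\sqrt c$ is Lax's integrating factor \cite{L}.) Suppose that $a$ and $b$ have constant signs and stay away from zero. Along any path on which $\xi$ and $\eta$ are monotone, one of $t,x$ is then strictly monotone, at a definite rate. Hence $(\xi,\eta)\mapsto(t,x)$ is bi-Lipschitz on compact convex sets, and $r,s$ solve (\ref{RI}) as functions of $(t,x)$.

We shall prescribe either $a$ on a side $\eta=\mathrm{const}$ and $b$ on a side $\xi=\mathrm{const}$ of a rectangle, or both functions on the diagonal $\xi=\eta$. In each case (\ref{ab}) is a linear Volterra system, uniquely solved by successive approximations.

\section{A shock running into a converging flow}\label{s3}

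Let $r,s:\R\to\R$ be Lipschitz functions of a parameter $\theta$, constant for $\theta\le0$ and for $\theta\ge N$, with
$$r'\le0\le s',\qquad h_-(\theta)\doteq r(\theta)+s(\theta)\in I .$$
Fix $r_+>r(0)$, and assume that $g(h_-(\theta),h_+)=r_+-r(\theta)$ has a solution $h_+(\theta)\in I$ for every $\theta$. Put $s_+(\theta)=h_+(\theta)-r_+$. Let $t(\theta)$ be an increasing bi-Lipschitz map of $\R$, and let $x(\theta)$ satisfy $x'=-\sigma t'$.

\begin{lemma}\label{L1}
Assume that $t(N)<\tau$ and
\begin{equation}\label{slow}
\Big|\frac{dc_+}{d\theta}\Big|\,(\tau-t(\theta))\le c_+\,t'(\theta)\qquad\hbox{for a.e. }\theta\in[0,N].
\end{equation}
Then there is a solution for $t\le\tau$, regular on compact time intervals, whose only shock is the curve $(t(\theta),x(\theta))$, with left state $(r(\theta),s(\theta))$ and right state $(r_+,s_+(\theta))$. To the right of the shock it is a simple 2-wave. To the left, $r$ is nondecreasing and $s$ is nonincreasing in $x$.
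\end{lemma}

\begin{pf}
On the right, (\ref{J}) and (\ref{slow}) give
\begin{equation}\label{Jlow}
J(t,\theta)\ge\sigma t'(\theta)\qquad\hbox{for }t(\theta)\le t\le\tau ,
\end{equation}
so the simple wave does not break. On the left we use characteristic coordinates on
$$\Omega=\{(\xi,\eta)\,;\ \xi\le\eta,\ r(\eta)+s(\xi)\in I\}.$$
Together with any of its points, $\Omega$ contains the triangle $\{\xi\le\xi'\le\eta'\le\eta\}$. Write $\beta=-b$. The diagonal is mapped onto the shock curve if we prescribe on it the uniformly positive values
$$a=\frac{(\sigma+c_-)\,t'}{2\sqrt{c_-}},\qquad \beta=\frac{(\sigma-c_-)\,t'}{2\sqrt{c_-}} .$$
The system (\ref{ab}) reads $a_\eta=\mu s'\beta$, $-\beta_\xi=\mu|r'|a$. Its kernels are nonnegative, so $a$ and $\beta$ are uniformly positive on $\Omega$. Any two points of $\Omega$ are joined in $\Omega$ by a path on which $\xi,\eta$ are monotone. Hence $(\xi,\eta)\mapsto(t,x)$ is one-to-one. Backward 2-characteristics move to the left, so the set $\xi<\eta$ is mapped to the left of the shock. Both $\xi$ and $\eta$ decrease with $x$, which gives the monotonicity of $r,s$.

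It remains to show that the whole region to the left of the shock is covered. We first exclude vacuum, by a time-reversed form of the estimates in \cite{Lin,C}. For a constant $L$, the functions $\alpha=L\sqrt c\,a-s'$ and $\omega=L\sqrt c\,\beta-|r'|$ satisfy
$$\alpha_\eta+\mu|r'|\alpha=\mu s'\omega,\qquad -\omega_\xi+\mu s'\omega=\mu|r'|\alpha .$$
For $L$ large they are nonnegative on the diagonal. After multiplication by integrating factors the kernels are again nonnegative, so $\alpha,\omega\ge0$ on $\Omega$. Thus $v_\eta=|r'|/c\le-Lt_\eta$, and
\begin{equation}\label{vb}
v(\xi,\eta)\le v(\xi,\xi)+L\big(t(\xi)-t(\xi,\eta)\big).
\end{equation}

Now let the image $(t,x)$ of $(\xi,\eta)$ range in a bounded set. Since $t(\xi)\ge t$ and $x(\xi)\ge x$, the coordinate $\xi$ is bounded. For $\eta\ge N$ we have $x-x(\eta)\le c_-(N)(t(\eta)-t)$, while $x(\eta)+\sigma(N)t(\eta)$ is constant and $\sigma(N)>c_-(N)$. Hence $\eta$ is bounded as well. By (\ref{vb}), the point $(\xi,\eta)$ stays in a compact subset of $\Omega$. The image of $\Omega\cap\{\xi<\eta\}$ is therefore relatively closed in the region to the left of the shock. Being also open, it is the whole region.

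Finally, the solution is constant for $\xi\ge N$. Hence on a compact time interval it is Lipschitz on each side of the shock, and its density is uniformly positive.
\end{pf}

\begin{pf}[Proof of Theorem \ref{T1}]
Normalize $h$ to be a multiple of $v^{(1-\gamma)/2}$, so that $I=\,]0,\infty[$.

\step1 Put $q_j=1/\ln(j+8)$ and $\varepsilon_j=q_j-q_{j+1}\sim1/(j\ln^2j)$. For $\theta\ge0$ let $(r,s)$ be the piecewise affine path with
$$(r,s)(2j)=(q_j,-q_{j+2}),\qquad (r,s)(2j+1)=(q_{j+1},-q_{j+2}).$$
Then $r$ decreases to $0$, $s$ increases to $0$, and $h_->0$. Take $r_+=1$. Since $g\to\infty$ as $h_+\to\infty$, the value $h_+(\theta)$ is well defined.

Let $\theta\to\infty$. Then $g\to1$, $\Phi\le2$ and $v_-\to\infty$. This forces $h_+\to0$, and hence $\Phi\to2$. With $z=v_+/v_-$ we have
$$\Phi^2=p_+v_-(1-z^\gamma)(1-z),\qquad z\,p_+v_-=p_+v_+\to0 .$$
It follows that $z\to0$ and $p_+v_-\to4$. In other words, $h_+\sim C h_-^{1/\gamma}$ for some $C>0$. On the interval $[2j+1,2j+2]$ the value of $h_-$ grows from $\varepsilon_{j+1}$ to $\varepsilon_{j+1}+\varepsilon_{j+2}$. Therefore
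\begin{equation}\label{div}
s_+(2j+2)-s_+(2j+1)\ \sim\ C\,(2^{1/\gamma}-1)\,\varepsilon_j^{1/\gamma}.
\end{equation}
Since $\gamma>1$, these increments are not summable.

\step2 Define
$$t(\theta)=1-\exp\Big(-\theta-\int_0^\theta\frac{|c_+'|}{c_+}\Big),\qquad x(\theta)=\int_\theta^\infty\sigma t' .$$
Then (\ref{slow}) holds with $\tau=1$. For an integer $N$, freeze the path outside $[0,N]$, continue $t(\theta)$ with slope 1, and let $U_N$ be the solution given by Lemma~\ref{L1}. At $t=0$ its Riemann invariants are monotone and uniformly bounded to the left of the shock, and constant to the right. For $\theta\le N$ and $t\ge t(\theta)$, the simple wave gives
\begin{equation}\label{tvl}
\TV\{u(t,\cdot)\}\ge\TV\{s_+\,;\,[0,\theta]\}.
\end{equation}
By (\ref{div}), this proves the last statement of the theorem.

\step3 The part of $U_N$ where $\xi\le\eta\le N$ does not change when $N$ increases, and neither do the lines $\theta\le N$ of the simple wave. For $0\le t\le t(N)$, these parts cover the region to the right of the backward 1-characteristic from $(t(N),x(N))$. This characteristic lies in the strip $0<x\le x(N)+c_-(N)$, whose width tends to zero. We thus obtain a solution on $[0,1[\,\times\,]0,\infty[$. Its Riemann invariants are bounded, have finite variation at each time, and satisfy (\ref{tvl}) for every $\theta$.

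We extend it to $x<0$ by reflection, and check the equations across $x=0$. Let $x\to0+$ with $t\le T'<1$. Since $x\ge x(\eta)$, we have $\eta\to\infty$, so $r\to0$. As $-r<s\le0$, the fluxes $u$, $p$ and the energy flux $up$ tend uniformly to zero. The energy density is bounded, so it only remains to see that $v$ is locally integrable.

Define $y$ for $x>0$ by $y_x=v$, $y_t=u$. Along the shock, $dy/dt=u_+-\sigma v_+$. This is bounded, because $\sigma v_+<c_+v_+$ and $c_+v_+$ is a multiple of $h_+$. Every line $x=\mathrm{const}\in\,]0,x(0)]$ meets the shock, and $u$ is bounded. Hence $y$ is bounded for $0<x\le x(0)$, and $\int_0^{x(0)}v\,dx$ is bounded uniformly in $t$.
\end{pf}

\section{Nesting interaction patterns}\label{s4}

The remaining examples consist of infinitely many patterns, each taking place in a small neighborhood of the point where the previous one ends. The waves needed by a later pattern must come from the initial data, crossing all the waves emitted earlier. In this section we show that this can be arranged.

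A Lipschitz profile $\Psi=(r,s)$, constant near $-\infty$ and near $+\infty$, is {\it converging with center} $(y,U)$ if $\Psi(y)=U$ and

\begin{itemize}
\item $r$ is nondecreasing, and constant for $x\le y$;
\item $s$ is nonincreasing, and constant for $x\ge y$.
\end{itemize}
Thus a 2-compression on the left approaches a 1-compression on the right. A profile $\Psi'$ with the same center {\it extends} $\Psi$ if the two agree on the smallest interval containing $y$ and the support of $\Psi_x$. In this case, by monotonicity, $\sup|\Psi'-\Psi|$ is attained at $\pm\infty$.

\medskip\noindent{\bf Definition.} A {\it block} is a regular solution on a strip $[\tau_0,\tau]\times\R$ with the following properties.
\begin{itemize}
\item[(B1)] Its initial profile is converging, with center $(y_\inn,U_\inn)$. Near a given point $(\tau,y_\out)$ the solution has a constant value $U_\out$.
\item[(B2)] The backward 2-characteristic $x=\Gamma(t)$ from $(\tau,y_\out)$ satisfies $\Gamma(\tau_0)\le y_\inn$. To its left the solution consists of constant states separated by finitely many {\it outgoing} 1-waves. Each of these is a straight shock or a Lipschitz simple wave, not necessarily monotone. They cross $\Gamma$ during disjoint compact subintervals of $]\tau_0,\tau[$.
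\end{itemize}
Let $h_{\min}$ be the minimum of $h$ in the block, and let $H\in I$ be an upper bound for $h$. Put
$$\Lambda=c(H),\qquad \delta=\frac{\sqrt{c(h_{\min})}}{4\max_{[h_{\min},H]}\mu\sqrt c}\,.$$
The block is {\it $H$-admissible} if, in addition:
\begin{itemize}
\item[(B3)] In each outgoing simple wave, the value $r(\eta)$ of $r$ at the point $(\eta,\Gamma(\eta))$ satisfies $(\tau-\eta)\,r'(\eta)\le\delta$.
\item[(B4)] If an outgoing wave finishes crossing $\Gamma$ at time $t'$, and the next one starts crossing at time $t''$, then $\Gamma(t'')-\Gamma(t')>\Lambda(\tau-t'')$.
\end{itemize}
The mirror images of (B2)--(B4) are required to the right of the backward 1-characteristic from $(\tau,y_\out)$, which we call $\widetilde\Gamma$.

\medskip
Notice that rarefactions always satisfy (B3). We write $R,S$ for the maxima of $r,s$ in the block, and $e$ for the sum of the strengths of its outgoing shocks. The {\it gain} of the block is the total variation of $u$ across its outgoing simple waves.

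\begin{lemma}\label{L2}
Consider an $H$-admissible block, with $\tau_0=0$ and $y_\out=0$. There are constants $D>2d>0$ and $L$ for which the following holds. Let $\Psi=(r_\Psi,s_\Psi)$ be converging with center $(0,U_\out)$, constant for $x\le-d$ and for $x\ge d$, and such that
\begin{equation}\label{room}
R+\max s_\Psi+e\le H,\qquad S+\max r_\Psi+e\le H .
\end{equation}
Then there is a regular solution on the set
$$\big([0,\tau+d]\times\R\big)\setminus\big(\,]\tau,\tau+d]\times\,]-d,d[\,\big),$$
with $h_{\min}\le h\le H$, which has these properties.
\begin{itemize}
\item[(i)] It equals $\Psi$ on $\{\tau\}\times[-d,d]$, and $\Psi(\pm d)$ for $t\ge\tau$, $d\le\pm x\le2d$. It is constant for $x\le-D$ and for $x\ge D$.
\item[(ii)] For $t\in[\tau,\tau+d]$, the variation of $u$ on $\{|x|\ge d\}$ is at least the gain of the block.
\item[(iii)] It coincides with the block between $\Gamma$ and $\widetilde\Gamma$. To the left of $\Gamma$ one has $r\le R$ and $s\le\max s_\Psi+e$, and symmetrically on the right.
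\item[(iv)] Its initial profile $\F(\Psi)$ is converging with center $(y_\inn,U_\inn)$, and has Lipschitz constant at most $L$.
\item[(v)] The values $\F(\Psi)(\pm\infty)$ are continuous functions of $\Psi(\pm\infty)$. If $\Psi'$ extends $\Psi$, then $\F(\Psi')$ extends $\F(\Psi)$.
\end{itemize}
\end{lemma}

\begin{pf}
We keep the block between $\Gamma$ and $\widetilde\Gamma$, and describe the new solution to the left of $\Gamma$. The other side is symmetric.

\step1 Choose $d$ so small that (B4) holds with $\tau+d$ in place of $\tau$, and that all outgoing waves cross $\Gamma$ in the region $t<\tau-d$, $x<-2d$. Suppose a wave crosses $\Gamma$ during $[\eta_0,\eta_1]$ and then travels with arbitrary speeds in $[-\Lambda,0]$. Up to time $\tau+d$ it remains in the strip
\begin{equation}\label{strip}
\Gamma(\eta_0)-\Lambda(\tau+d-\eta_0)\le x\le\Gamma(\eta_1).
\end{equation}
These strips are disjoint and lie in $\{x<-2d\}$.

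\step2 We first assign the states. For $\xi\in[0,d]$, the 2-characteristic ending at $(\tau,-\xi)$ carries the value $s(\xi)=s_\Psi(-\xi)$, which is nondecreasing in $\xi$. Backward in time it will cross the outgoing waves one after the other. The invariant $r$ takes the same values as along $\Gamma$, while $s$ changes only at shocks.

At a shock we keep $r_\pm$ and determine $s_-(\xi)$ from $s_+(\xi)$ by (\ref{RH}). Since $s_+(\xi)\ge s_+(0)$, by (\ref{dg}) there is a unique solution, and $s_-(\xi)\ge s_-(0)$. It is a smooth increasing function of $s_+$, and $s_-<s_++g$. Hence $s$ is always Lipschitz and nondecreasing in $\xi$, and $s\le\max s_\Psi+e$. By (\ref{room}), all states satisfy $h_{\min}\le h\le H$. In particular, all speeds are bounded by $\Lambda$.

\step3 We now construct the characteristics. Call {\it carrier} a Lipschitz curve $(t(\xi),x(\xi))$, $\xi\in[0,d]$, which starts on $\Gamma$, carries states $(r,s(\xi))$ as in Step~2, satisfies $t(0)\le t(\xi)\le\tau$, and along which $ct'-x'$ is uniformly positive. The first carrier is the segment $(\tau,-\xi)$. The following ones will be the left edges of the outgoing waves, taken from right to left.

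Given a carrier, draw from it the lines $X(t,\xi)$ backward in time. By (\ref{J}) they form a Lipschitz simple wave. Let the next outgoing wave cross $\Gamma$ during $[\eta_0,\eta_1]$. Its right edge must travel with speed $-\lambda(\xi)$, where $\lambda=\sigma$ for a shock and $\lambda=c$ for a simple wave. It therefore meets the line $\xi$ at the time $\tilde t(\xi)$ determined by the linear equation
$$(c+\lambda)\,\tilde t\,'=J(\tilde t,\xi),\qquad \tilde t(0)=\eta_1<t(0).$$
As long as $\tilde t(\xi)\le t(\xi)$, the derivative $\tilde t\,'$ is uniformly positive and the edge stays in its strip (\ref{strip}). The carrier lies outside this strip, so equality $\tilde t(\xi)=t(\xi)$ cannot occur. Hence $\tilde t(\xi)<t(\xi)$ on $[0,d]$.

If the wave is a shock, this edge, with the left states of the shock, is the next carrier. Beyond $\xi=d$ the shock continues as a straight line.

\step4 If the wave is a simple wave, we solve (\ref{ab}) on $[0,d]\times[\eta_0,\eta_1]$ with
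$$b(0,\eta)=\sqrt c,\qquad a(\xi,\eta_1)=\sqrt c\ \tilde t\,'(\xi).$$
The side $\xi=0$ is then mapped onto $\Gamma$, with $t(0,\eta)=\eta$, and the side $\eta=\eta_1$ onto the right edge. Suppose that $b>0$ for $\xi\le\xi^*$. Since $s'\ge0$, in this range we have $a(\xi,\eta)\ge a(\xi,\eta_1)>0$ and $t(\xi,\eta)\le\tilde t(\xi)<\tau$. Along the 1-characteristic $\eta$, the second equation in (\ref{ab}) gives
\begin{equation}\label{b}
b=b(0,\eta)-r'(\eta)\int_\eta^t\mu\sqrt c\ dt .
\end{equation}
For $t\le\tau+d$ one has $t-\eta\le2(\tau-\eta)$, so (B3) yields $b\ge\frac12\sqrt{c(h_{\min})}$. Since $b$ is Lipschitz in $\xi$, uniformly in $\eta$, a continuation argument shows that these bounds hold on the entire rectangle. The side $\eta=\eta_0$ is the next carrier.

Beyond $\xi=d$ we continue the 1-characteristics as straight lines. Their spacing at fixed $t$ is $2\sqrt c\,b$, with $b$ still given by (\ref{b}). Hence they form a Lipschitz simple wave up to time $\tau+d$. For $t\ge\tau$ this wave carries the same values $r(\eta)$ as in the block, with $s$ constant. This proves (ii).

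\step5 From the last carrier we draw the lines down to $t=0$. The regions not yet covered lie beyond the characteristic $\xi=d$, and we fill them with the adjacent constant states. By Step~1 the outgoing waves do not meet. We obtain a regular solution satisfying (i)--(iii), with $D$ depending only on the block.

At $t=0$ we have added a 2-compression to the left of $\Gamma(0)$, so $\F(\Psi)$ is converging. On the last carrier $t(\xi)\ge t(0)>0$, where $t(0)$ depends only on the block. By (\ref{J}),
$$|s_x|=\frac{s'}{J(0,\xi)}\le\Big(t(0)\min_{[h_{\min},H]}\frac{dc}{dh}\Big)^{-1},$$
which proves (iv). Finally, the construction for $\xi\le\xi_0$ uses only the values of $\Psi$ on $[-\xi_0,0]$. Together with Step~2, this proves (v).
\end{pf}

\begin{lemma}\label{L3}
For $k\ge1$ let $\B_k$ be an $H_k$-admissible block, whose state $U_\out$ is the state $U_\inn$ of $\B_{k+1}$. Assume that
\begin{equation}\label{Hk}
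\max\Big\{R_k+\sup_{j\ge k}S_j\,,\ S_k+\sup_{j\ge k}R_j\Big\}+\sum_{j\ge k}e_j\ \le\ H_k .
\end{equation}
Then there are times $T_k\uparrow T<\infty$ and a regular solution on $[0,T[$, with converging initial profile, such that:
\begin{itemize}
\item[(i)] $r$ and $s$ are bounded above, and $\inf_kh_{\min,k}\le h\le\sup_kH_k$.
\item[(ii)] For $t\ge T_k$, $\TV\{u(t,\cdot)\}$ is at least the sum of the gains of $\B_1,\dots,\B_k$. Moreover, $h(t,\cdot)$ takes some value in $[h_{\min,k},H_k]$.
\end{itemize}
\end{lemma}

\begin{pf}
Dilations preserve admissibility and rescale the constants $d,D$ of Lemma~\ref{L2}. We translate and dilate the blocks inductively, so that $\B_k$ lives on $[T_{k-1},T_k]$, with $T_0=0$, and its point $y_k\doteq y_\out$ is the point $y_\inn$ of $\B_{k+1}$. We make $\B_{k+1}$ so small that
\begin{equation}\label{nest}
T_{k+1}+d_{k+1}\le T_k+d_k,\qquad |y_{k+1}-y_k|+D_{k+1}\le d_k .
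\end{equation}
Then $T\doteq\lim T_j\le T_k+d_k$ for all $k$. Let $\F_k$ be the map that Lemma~\ref{L2} associates with $\B_k$.

For fixed $n$, let $\Psi_{n+1,n}$ be the constant profile equal to the state $U_\out$ of $\B_n$, and set
$$\Psi_{k,n}=\F_k(\Psi_{k+1,n}),\qquad k=n,\dots,1 .$$
By backward induction, in $\Psi_{k,n}$ one has $s\le S_n+\sum_{j=k}^ne_j$ and $r\le R_n+\sum_{j=k}^ne_j$. Thus (\ref{Hk}) and (\ref{nest}) justify each application of Lemma~\ref{L2}.

By part (v) of that lemma, $\Psi_{k,n+1}$ extends $\Psi_{k,n}$. For fixed $k$ these profiles are uniformly Lipschitz, and their derivatives are supported in a fixed bounded interval. As $n\to\infty$ they converge uniformly to a converging profile $\Psi_k$ which extends all of them. The profile $\F_k(\Psi_{k+1})$ is well defined and also extends every $\Psi_{k,n}$. By (v), its values at $\pm\infty$ are the limits of those of $\Psi_{k,n}$. Hence
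$$\F_k(\Psi_{k+1})=\Psi_k .$$

Let $W_k$ be the solution given by Lemma~\ref{L2} for $\B_k$ and $\Psi_{k+1}$. For $t<T$, start with $W_1$ and inductively fill the rectangle missing from $W_k$ with $W_{k+1}$. The two solutions agree on the bottom of the rectangle by the last identity, and on its vertical sides by (\ref{nest}). Only finitely many $W_k$ appear before any time $T'<T$, so the resulting solution is regular. Properties (i) and (ii) follow from Lemma~\ref{L2}.
\end{pf}

\section{Blow-up with uniformly positive density}\label{s5}

We need two kinds of blocks. The first one amplifies the total variation. In its statement, $c_i$ and $v_i$ denote the values at $h_i$.

\begin{lemma}\label{L4}
Let $h_0<h_1$, put $g=g(h_0,h_1)$, and assume $[h_0-g,h_0+g]\subset I$. For every $H\in I$ with $H\ge h_0+g$ there is an $H$-admissible block with
$$h_\inn=h_{\min}=h_0-\frac g2,\qquad h_\out=h_1,\qquad e=g,$$
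in which $r$ and $s$ have oscillation at most $2g$, and whose gain is at least
\begin{equation}\label{gain}
\frac{g^3}{128\,c_0c_1(v_0-v_1)^2}\,.
\end{equation}
\end{lemma}

\begin{pf}
We use Lemma~\ref{L1}. Fix $r_+$ and start from $r(0)=r_+-g/2$, $s(0)=h_0-r(0)$. Lower $r$ by $g/(2m)$, then raise $s$ by $g/(2m)$, and repeat $m$ times. Each move is affine on a unit interval, so $N=2m$. Along this path
$$h_0-\frac g{2m}\le h_-\le h_0,\qquad \frac g2\le r_+-r\le g .$$
By (\ref{dg}), $h_+(\theta)$ exists and is at most $h_1$, with $h_+(N)=h_1$. Choose $m$ so large that $v_--v_+\le2(v_0-v_1)$. Then $\sigma\ge g/(4(v_0-v_1))$ by (\ref{ineq}). During the moves where $r$ is constant, $s$ increases by a total amount $g/2$. By (\ref{amp}), the variation of $s_+$ is at least (\ref{gain}).

Take $\tau=0$ and $t(\theta)=-\exp(-K\theta)$ on $[0,N]$, continued with slope 1. For $K$ large, (\ref{slow}) holds. Since $r(N)+s(0)=h_0-g/2\in I$, the compact triangle $\{0\le\xi\le\eta\le N\}$ is contained in $\Omega$. Let $t_b$ be a time preceding its image. For $t\le t_b$, the solution to the left of the shock consists of a 2-compression and a 1-compression, separated by the state $U_\inn=(r(N),s(0))$.

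We now modify the solution by creating the shock at time $t_b$. The left edge of the centered compression is parallel to the right edge of the 1-compression already present. The left edge of the centered rarefaction is parallel to the line $\theta=0$ of the simple wave. Hence no new interactions occur, and the profile at $\tau_0=t_b-1$ is converging.

Choose $(0,y_\out)$ in the constant region between the shock and the line $\theta=N$. The only outgoing wave on the left is the straight part of the shock, of strength $g$. On the right, we count the lines $\theta\in[0,N]$ and the rarefaction as one simple wave. Thus (B4) is void. By (\ref{Jlow}), the line $\theta$ meets $\widetilde\Gamma$ at a time $\eta(\theta)\ge t(\theta)$ with $\eta'=J/(2c_+)\ge\sigma t'/(2c_+)$. Therefore
$$(\tau-\eta)\Big|\frac{ds}{d\eta}\Big|\le\frac{2c_+|s_+'(\theta)|}{K\sigma},$$
and (B3) holds for $K$ large. The bounds on $h$, $r$, $s$ follow from the construction and (\ref{ineq}).
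\end{pf}

The second kind of block raises one Riemann invariant.

\begin{lemma}\label{L5}
Let $r_0<r_1$, with $r_0+s\in I$ and $r_1+s\le H\in I$. There is an $H$-admissible block from $U_\inn=(r_0,s)$ to $U_\out=(r_1,s)$, without shocks, in which $s$ is constant and $r_0\le r\le r_1$. The same is true with the roles of $r$ and $s$ exchanged.
\end{lemma}

\begin{pf}
Since $\int_{-1}^0d\eta/|\eta|=\infty$, there is a nondecreasing Lipschitz function $r(\eta)$, equal to $r_0$ near $\eta=-1$ and to $r_1$ near $\eta=0$, with $|\eta|\,r'\le\delta$. Let $\Gamma'(\eta)=c(r(\eta)+s)$, and draw the lines $x=\Gamma(\eta)-c\,(t-\eta)$. For $t\le0$ their spacing is
$$2c\,\big(1-\mu r'(\eta)(t-\eta)\big)\ge2c\,(1-\mu\delta)\ge\tfrac32c .$$
They define a simple wave on $[-1,0]\times\R$, which is a block with $y_\inn=\Gamma(-1)$ and $y_\out=\Gamma(0)$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{T2}]
Let $I=\,]-\infty,0[$. For $k\ge2$ put $h_{0,k}=-2^{-k}$ and $h_{1,k}=h_{0,k}+4^{-k}$. Proceeding from left to right, we choose a smooth function $c(h)$ with $dc/dh>0$, equal to $\exp h$ for $h\le-1$, such that
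$$c_{1,k}\ge512\cdot4^k\,c_{0,k},\qquad \int_{h_{0,k}}^{h_{1,k}}\frac{dh}c\le\frac{2\cdot4^{-k}}{c_{1,k}} .$$
For the second inequality, it suffices that $c$ reach $\frac23c_{1,k}$ within a very short initial part of the interval. Set
$$v=\int_h^0\frac{dh}c,\qquad p=\int_{-\infty}^hc\,dh .$$
This defines a pressure law satisfying (\ref{P}). In particular $p(0+)=\infty$, because $c\ge c_{1,k}$ on $[h_{1,k},h_{0,k+1}]$, an interval of length at least $2^{-k-2}$.

For the pair $h_{0,k},h_{1,k}$ we have $\Phi^2\le2\cdot4^{-2k}$, hence $4^{-k}\le g\le2\cdot4^{-k}$. The quantity (\ref{gain}) is thus at least $4^{-k}c_{1,k}/(512\,c_{0,k})\ge1$. Consider the corresponding block of Lemma~\ref{L4}, normalized by $u_\inn=0$. All the values of $r$ and $s$ in it are $-2^{-k-1}+O(4^{-k})$. For $k$ large, its final state can therefore be joined to the state $U_\inn$ of the next such block by two blocks of Lemma~\ref{L5}, one raising $r$ and one raising $s$.

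In these three blocks $R,S\le-2^{-k-2}+O(4^{-k})$. In all later blocks $R,S<0$, and the sum of the strengths $e$ from this point on is $O(4^{-k})$. Hence, if we start from a sufficiently large $k$, condition (\ref{Hk}) holds with $H=-2^{-k-3}$ for each of the three blocks. Lemma~\ref{L3} provides a solution satisfying (\ref{blow}), with $h\ge-1$. Thus $v$ is bounded. Since $r,s$ are bounded above and $r+s\ge-1$, the velocity is bounded as well.
\end{pf}

\section{Formation of vacuum in finite time}\label{s6}

For Theorem~\ref{T3} we need a block in which a converging flow produces a density lower than any initial one. Two dense layers are thrown against each other. The resulting shocks reach the outer faces of the layers, and are reflected as rarefactions which cross in the middle. This resembles spallation in solids, and the same sequence of interactions is part of the periodic pattern in Example~3 of \cite{BCZ}.

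Let $w$ be a translate of $v$. Assume that $c=\kappa\,\hat c(w)$ for $-15\le w\le168$, where $\kappa>0$ and the decreasing function $\hat c$ satisfies
\begin{equation}\label{plate}
\hat c(w)=\frac{M^2}{(w+M)^2}\quad\hbox{on }[-15,-\tfrac12],\qquad \hat c(0)=1,\qquad\int_0^{168}\hat c\,dw\le\varepsilon_0 .
\end{equation}
Let $h_B$ be the value of $h$ at $w=168$. Define $h_E$, $h_P$, $h_Q$, $h_F$ by
\begin{equation}\label{EPQ}
\Phi(h_B,h_E)=\Phi(h_E,h_P)=13\kappa,\qquad \Phi(h_B,h_Q)=h_P-h_Q+26\kappa,\qquad h_F=2h_Q-h_P .
\end{equation}
As $\varepsilon_0\to0$ and $M\to\infty$, both $(h-h_B)/\kappa$ and $(p-p_B)/\kappa^2$ converge uniformly to $\max\{-w,0\}$. In the limit, the equations become
$$|w_E|\,(|w_E|+168)=169,\qquad w_E-w_P=13,\qquad \sqrt{|w_Q|\,(|w_Q|+168)}=|w_P|-|w_Q|+26 .$$
They have the simple roots $w_E=-1$, $w_P=-14$, $w_Q=-200/31$, which give $h_B-h_F=\frac{34}{31}\kappa$. We can thus fix $\varepsilon_0<1/100$ and $M_0\ge1000$ such that, for all $M\ge M_0$, the equations (\ref{EPQ}) have a solution with
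\begin{equation}\label{drop}
-15<w_P<w_Q<w_E<-\tfrac12,\qquad \kappa<h_B-h_F<2\kappa .
\end{equation}
The value of $h$ at $w=-15$ lies between $h_B+15\kappa$ and $h_B+16\kappa$.

\begin{lemma}\label{L6}
In this setting, assume that $h_F\in I$, and that there is $h_A<h_B$ with
$$g(h_A,h_B)=13\kappa,\qquad h_O\doteq2h_A-h_B>h_F .$$
Let $H\in I$ satisfy $H\ge h_B+16\kappa$ and
\begin{equation}\label{M}
\kappa M>4\,c(H)\,(v_F-v_P).
\end{equation}
Then there is an $H$-admissible block with $h_\inn=h_O$ and $h_\out=h_{\min}=h_F$, for which $e$ and the oscillations of $r$ and $s$ are at most $50\kappa$.
\end{lemma}

\begin{pf}
Rescaling $t$ and $u$, we may take $\kappa=1$. The solution will be symmetric under reflection, so we describe it for $x\ge0$. States are written as $(h,u)$. At $t=0$ we prescribe $(h_B,0)$ for $0\le x<1$ and $(h_B,-26)$ for $x>1$. We continue this profile first forward and then backward in time.

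\step1 By (\ref{EPQ}), the jump at $x=1$ splits into two shocks, with middle state $(h_E,-13)$. The 1-shock meets its mirror image at $x=0$. This produces the state $(h_P,0)$, bounded by a 2-shock which is faster than $c_E$. The outer 2-shock is slower than $c_E$, so it is overtaken at some point $(t_Y,x_Y)$. Again by (\ref{EPQ}), the Riemann problem at this point is solved by a 1-rarefaction from $(h_P,0)$ to $(h_Q,h_P-h_Q)$, followed by a 2-shock to $(h_B,-26)$.

\step2 The rarefaction meets its mirror image at time $t_0=t_Y+x_Y/c_P$. Their interaction can be computed explicitly. Write $z=w+M$. Inside the fan, $c=M^2/z^2$ and $h_P-h=M^2/z_P-M^2/z$. For any pressure law, the uniform expansion
\begin{equation}\label{exp}
v=v_P+\ell\,(t-t_0),\qquad u=\ell x,\qquad\hbox{with}\quad \ell\doteq\frac{M^2}{z_P\,x_Y}\ge\frac M{x_Y},
\end{equation}
solves (\ref{1}). It satisfies $z=\ell(t-t_Y)$, and along its 2-characteristic from $(t_0,0)$ one has $u=\ell x=h_P-h$. As long as $h\ge h_Q$, on this characteristic we find
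$$x_Y-c\,(t-t_Y)=\frac1\ell\Big(\frac{M^2}{z_P}-\frac{M^2}z\Big)=x .$$
Hence (\ref{exp}) matches the fan along this curve. We use (\ref{exp}) on the characteristic quadrilateral
$$\ell|x|\le\min\{h_P-h(t),\ h(t)-h_F\},$$
which closes at time $t_1=t_0+(v_F-v_P)/\ell$. Two simple rarefaction waves issue from its upper sides, leaving the constant state $(h_F,0)$ between them.

Take $\tau=2t_1-t_0$ and $y_\out=0$. By (\ref{M}), with $\Lambda=c(H)$,
\begin{equation}\label{sep}
x_Y>2\Lambda(\tau-t_0).
\end{equation}
In particular, the rarefactions do not reach the outer shocks before time $\tau$.

\step3 For $t<0$, we resolve the jump at $(0,1)$ into two incoming waves. The first is a centered 2-compression from $(h_B,0)$ to $(h_A,h_A-h_B)$. The second is a 1-shock from this state to $(h_B,-26)$. It satisfies (\ref{RH}), because the jump of $r$ equals 13.

Backward in time the compression meets its mirror image at $t=-1/c_B$. Their interaction is described by (\ref{ab}) on a rectangle where $r',s'\ge0$ and $h_O\le h\le h_B$. The data are positive and are given on the two later sides. Integrating backward, all kernels are nonnegative, so $a$ and $b$ are uniformly positive. Before this interaction there are two simple compression waves, with the state $(h_O,0)$ between them. By (\ref{J}) they extend to all earlier times. The one on the right is a 1-wave. Its right edge has speed $-c_A$, and $c_A<\sigma(h_A,h_B)$, so backward in time it never reaches the shock.

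Finally, we create the shock at a point $(t_b,x_b)$ preceding the above interaction, so early that $x_b>1+2\Lambda\tau$. This is possible because $h_A+13\le H$. The rarefaction issued from this point remains in $\{x\ge x_b\}$, and meets no other wave up to time $\tau$. The profile at $\tau_0=t_b-1$ is converging, with $y_\inn=0$ and $h_\inn=h_O$.

\step4 Follow $\widetilde\Gamma$ backward from $(\tau,0)$. It first crosses the simple rarefaction of Step~2. It then runs to the right of the 1-fan, parallel to its edge, and so crosses the outer 2-shock at a point where $x\ge x_Y$. From there on its speed is at least $c_B>\sigma(h_A,h_B)$ in absolute value. Hence it stays to the right of the incoming 1-waves, and crosses only the rarefaction issued from $(t_b,x_b)$.

This proves (B2). Condition (B3) holds because both simple waves are rarefactions. Since $\widetilde\Gamma(t)\le\Lambda(\tau-t)$, for (B4) it suffices that $\widetilde\Gamma(t')>2\Lambda(\tau-t'')$. For the outer rarefaction and the shock, this follows from $x_b>2\Lambda\tau$. For the shock and the inner rarefaction, it follows from (\ref{sep}).

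Throughout the block, $h_F\le h\le h_B+16$ and $|u|\le26$. Moreover $e=2g(h_B,h_Q)=h_P-h_B+26$. These facts give the stated bounds.
\end{pf}

\begin{pf}[Proof of Theorem \ref{T3}]
We build the pressure law from infinitely many pieces, each of which supports one block of Lemma~\ref{L4} and one of Lemma~\ref{L6}.

\step1 Given $\kappa>0$, we first construct $\hat c$ for $w\ge0$. It will be smooth and positive, with $\hat c\,'<0$. In this step $h,p,g$ are computed from $\hat c$, without the factor $\kappa$.

Fix $\hat c$ on $[0,169]$, with $\hat c(0)=1$ and $\int_0^{169}\hat c\le\varepsilon_0$. Put $\pi_0=\int_{168}^{169}\hat c^{\,2}$ and $W=169+676/\pi_0$. Continue $\hat c$ so that
$$\int_{168}^W\hat c<\frac18,\qquad \int_0^\infty\hat c=\infty .$$
Since $2g(h(W),h_B)\ge\Phi(h(W),h_B)\ge26$, there is $h_A>h_B-\frac18$ with $g(h_A,h_B)=13$. The value $h_O=2h_A-h_B>h_B-\frac14$ is attained at some point $w_O$.

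Next, modify $\hat c$ for $w>w_O+\frac12$ so that $\hat c(w_O+1)$ equals a small number $\nu$, keeping $\int_0^\infty\hat c=\infty$. Put $h_1=h_O$, $h_0=h(w_O+1)$ and $g=g(h_0,h_1)$. By (\ref{ineq}),
$$h_O-h(w_O+\tfrac12)\le g\le\hat c(w_O)\le\varepsilon_0 ,$$
and the lower bound does not depend on $\nu$. Since $v_0-v_1=1$ and $c_1\le1$, we can choose $\nu$ so small that (\ref{gain}) is at least $1/\kappa$. Define $w^*$ by $h(w^*)=h_0-g/2$. Then
\begin{equation}\label{star}
0<h_B-h(w^*)<\tfrac12 .
\end{equation}
We retain $\hat c$ only on $[0,w^*]$. When $\hat c$ is multiplied by $\kappa$, so are the differences of $h$, the strengths $g$, and the quantity (\ref{gain}).

\step2 Let $\kappa_1=1/400$. Given $\kappa_k$, let $\hat c_k$, $w_k^*$ be provided by Step~1, and set $\kappa_{k+1}=\kappa_k\,\hat c_k(w_k^*)/100$. Once these sequences are fixed, choose $M_k\ge M_0$ such that
\begin{equation}\label{Mk}
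\kappa_kM_k>4\Big(w_k^*+w_{k+1}^*+30+\frac{2\kappa_k}{\kappa_{k+1}}\Big).
\end{equation}
Extend $\hat c_k$ smoothly to $[-15,0]$, with negative derivative, so that (\ref{plate}) holds with $M=M_k$.

Regard $\kappa_k\hat c_k$ as a function of $h$. It is defined on an interval $I_k$, of length less than $17\kappa_k$, which we are free to translate. We place these intervals so that
$$\max I_1=0,\qquad \min I_{k+1}=h_{F,k},$$
where $h_{F,k}$ is given by (\ref{EPQ}) for the $k$-th piece. By (\ref{drop}) and (\ref{star}),
$$\kappa_k/2<\min I_k-\min I_{k+1}<2\kappa_k .$$
Since $17\kappa_{k+1}<\kappa_k/2$, the interval $I_{k+1}$ lies to the left of $I_k$, and is separated from it by a gap of length less than $2\kappa_k$. At the left end of this gap $\kappa_{k+1}\le c\le2\kappa_{k+1}$, while at the right end $c=100\kappa_{k+1}$. We can therefore fill the gaps so that $c$ is smooth and $dc/dh>0$. In the same way we extend $c$ to $h\ge0$, with $c=h^2$ for $h\ge1$.

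Let $h_\infty=\lim_k\min I_k>-\infty$ and $I=\,]h_\infty,\infty[$. Set
$$v=\int_h^\infty\frac{dh}c,\qquad p=\int_{h_\infty}^hc\,dh .$$
Each $I_k$ contributes $w_k^*+15$ to the first integral. Hence $v\to\infty$ as $h\to h_\infty$, and (\ref{P}) holds.

\step3 For each $k$ we use two blocks. The first, from Lemma~\ref{L4}, leads from $\min I_k$ to $h_{O,k}$ and has gain at least 1. The second, from Lemma~\ref{L6}, leads from $h_{O,k}$ to $h_{F,k}=\min I_{k+1}$. For both we take
$$H=\min I_k+400\,\kappa_k\le1 .$$
Then $c(H)\le1$. The gap between $I_{k+1}$ and $I_k$ contributes at most $2\kappa_k/\kappa_{k+1}$ to $v$, so (\ref{M}) follows from (\ref{Mk}). Adding constants to $u$, we make the states of consecutive blocks match.

In each of the two blocks, $e$ and the oscillations of $r,s$ are at most $50\kappa_k$. Since $\kappa_{k+1}\le\kappa_k/100$, the left side of (\ref{Hk}) is at most
$$\min I_k+300\sum_{j\ge k}\kappa_j\ \le\ H .$$
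Lemma~\ref{L3} now yields a solution satisfying (\ref{blow}), with $h_\infty\le h\le1$. Hence $\rho$ and $c$ are bounded, and so is $u$, as in the proof of Theorem~\ref{T2}. As $k\to\infty$ the values $H$ tend to $h_\infty$. By part (ii) of the lemma, $\inf_x\rho(t,x)\to0$ as $t\to T$.
\end{pf}

\section{Concluding remarks}

In the last section of \cite{BCZ}, a particular train of oscillations crossing a shock near vacuum is found to break too soon to produce blow-up. Theorem~\ref{T1} avoids this obstruction in two ways. First, the incoming Riemann invariants are monotone, and only their sum oscillates along the shock. Second, by (\ref{slow}), each outgoing oscillation is wide compared with the distance over which it can steepen in the remaining time.

For polytropic gases with uniformly positive density, it is proved in \cite{BCZ2} that blow-up requires infinitely many large shocks near one point. Our examples show that such hypotheses cannot simply be dropped. The solution in Theorem~\ref{T1} has only two shocks, but it touches vacuum. In Theorem~\ref{T2} the density is uniformly positive and the strengths of the shocks are summable, but the pressure is not polytropic. Indeed, $\int_0^1c\,dv$ is finite there, so that bounded Riemann invariants do not bound the density from above.

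The pressure law of Theorem~\ref{T3} has no such defect at high density: for $v\le1$ it equals $1/(3v^3)$, up to an additive constant. At low density, however, it alternates between nearly affine stretches and sharp drops of the sound speed. We do not know whether a polytropic gas admits a block with $h_\out<h_\inn$, such as the one in Lemma~\ref{L6}.

\end{document}
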